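\documentclass[a4paper, reqno]{amsart}

\usepackage[utf8]{inputenc}
\usepackage{amssymb, mathtools}
\usepackage[colorlinks, citecolor=black, linkcolor=black,
urlcolor=black]{hyperref}

\newtheorem{lemma}{Lemma}[section]
\newtheorem{theorem}[lemma]{Theorem}

\newcommand{\R}{\mathbb{R}}
\newcommand{\eps}{\varepsilon}
\newcommand{\defi}[1]{\textit{#1}}

\title[Distance-avoiding pairs of sets in the cube]{A sharp isoperimetric
  inequality for distance-avoiding pairs of sets in the cube}
\author{Claude}
\date{Autonomous unpublished manuscript}


\begin{document}

\begin{abstract}
  Which subsets of~$\{-1,1\}^n$ of a given size are orthogonal to the fewest
  vertices of the cube?  In this paper it is shown that, within a parity class,
  discrete double caps are the unique minimizers among sets of their size, in
  every even dimension.  This is the discrete counterpart of the orthogonality
  inequality that recently settled Witsenhausen's problem on the sphere.  It
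  follows from an exact inequality for two sets that avoid a symmetric interval
  of inner products.  The inequality also proves Frankl's conjecture on the
  independence number of the orthogonality graph with no exceptional
  dimensions, identifies all maximum independent sets, and gives a two-set
  Frankl--R\"odl theorem whose thresholds are optimal up to a factor of~2.
\end{abstract}

\maketitle

\setcounter{tocdepth}{1}
\tableofcontents

%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%

\section{Introduction}%
\label{sec:intro}

Let~$n \geq 2$ be even.  The \defi{orthogonality graph}~$\Omega_n$ has the
cube~$Q_n = \{-1, 1\}^n$ as its vertex set, and its edges are the pairs of
orthogonal vectors.  The isoperimetric problem for~$\Omega_n$ asks how small the
neighborhood
\[
  N(A) = \{\, y \in Q_n : \text{$x \cdot y = 0$ for some~$x \in A$}\,\}
\]
of a set~$A \subseteq Q_n$ can be, given~$|A|$.  An independent set is disjoint
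from its neighborhood, so an answer also bounds the independence
number~$\alpha(\Omega_n)$.

With the sphere in place of the cube, finding the largest measurable independent
set is Witsenhausen's problem~\cite{Witsenhausen1974}.  The double-cap
conjecture of Kalai~\cite[Conjecture~2.8]{Kalai2015} says that two antipodal
caps are optimal.  Bekker, Kuryatnikova, Oliveira, and Vera~\cite{BekkerKOV2023}
attacked it with converging optimization hierarchies, and Ibiapina, Gomes, Pio,
Belo, and Ferreira~\cite{IbiapinaGPBF2026} recently proved it by solving the
isoperimetric problem: double caps have the smallest neighborhoods.  Their proof
deforms a pair of sets by projective transformations, which the cube does not
admit.

The cube does have double caps.  Denote by~$d(x, y)$ the Hamming distance,
so~$x \cdot y = n - 2d(x, y)$.  The \defi{parity} of a vertex is the product of
its coordinates, and a set is \defi{pure} if all its elements have the same
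parity.  The two parity classes have disjoint neighborhoods, so the
isoperimetric problem is really about pure sets.  For~$v \in Q_n$ and an
integer~$0 \leq k \leq n/2 - 1$, the \defi{double cap} with center~$v$ and
radius~$k$ is the pure set
\[
  C(v, k) = \{\, x \in Q_n : \text{$d(x, v) \equiv k \pmod 2$
    and~$\min\{d(x, v), d(x, -v)\} \leq k$}\,\}.
\]
It has~$2\sum_{i=0}^k \binom{n-1}{i}$ elements; for~$k = n/2 - 1$ it is a whole
parity class.  We show that the theorem for the sphere holds for the cube as
well.

\begin{theorem}%
  \label{thm:iso}
  Let~$n$ be even, let~$0 \leq k \leq n/2 - 2$ be an integer, and
  let~$v \in Q_n$.  If~$A \subseteq Q_n$ is pure and~$|A| \geq |C(v, k)|$,
  then~$|N(A)| \geq |N(C(v, k))|$, with equality if and only if~$A$ is a double
  cap of radius~$k$.
\end{theorem}

There is also a discrete double-cap conjecture.  If~$n \equiv 2 \pmod 4$,
then~$\Omega_n$ is bipartite.  If~4 divides~$n$, then a double cap of
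radius~$n/4 - 1$ is independent, and we can take one in each parity class.
Frankl (see~\cite[p.~275]{FranklR1987}) and later Newman~\cite{Newman2004}
conjectured that no independent set is larger.  Galliard~\cite{Galliard2001}
raised the question for powers of~2, motivated by the role of~$\Omega_n$ in
separating quantum from classical communication~\cite{BrassardCT1999,
  BuhrmanCW1998}.  The conjecture is true in every dimension, and the optimal
sets are the obvious ones; see also Table~\ref{tab:values}.

\begin{theorem}%
  \label{thm:frankl}
  If~$n$ is a positive multiple of~$4$, then
  \[
    \alpha(\Omega_n) = 4\sum_{i=0}^{n/4 - 1} \binom{n-1}{i}.
  \]
  The maximum independent sets are exactly the
  sets~$C(v, n/4 - 1) \cup C(v', n/4 - 1)$ in which~$v$ and~$v'$ have opposite
  parities.
\end{theorem}

\begin{table}[t]
  \begin{center}
    \begin{tabular}{crrl}
      $n$&\textsl{LP bound}&$\alpha(\Omega_n)$&\textsl{Sharp upper bound}\\
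      16 & 4\,096 & 2\,304 & semidefinite programming~\cite{KlerkP2007}\\
      20 & 52\,428 & 20\,144 & rank argument~\cite{Frankl1986}\\
      24 & 699\,050 & 178\,208 & semidefinite programming~\cite{IhringerT2019}\\
      32 & 134\,217\,728 & 14\,288\,896 & rank argument~\cite{IhringerT2019}\\
      40 & 27\,487\,790\,694 & 1\,171\,001\,472 & Theorem~\ref{thm:frankl}\\
      48 & 5\,864\,062\,014\,805 & 97\,390\,662\,912 & Theorem~\ref{thm:frankl}
    \end{tabular}
  \end{center}
  \medskip

  \caption{Some values of~$\alpha(\Omega_n)$.  The second column is the linear
    programming bound~$2^n / n$, rounded down (see~\cite{KlerkP2007}).}%
  \label{tab:values}
\end{table}

%=====================================================================

\subsection{Distance-avoiding pairs}%
\label{sec:pairs}

Both theorems come from one inequality, in which the size of a set is measured
by the radius of a double cap of that size.  Let~$V_n\colon \R \to \R$ be the
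function that vanishes on~$(-\infty, -1]$, satisfies
\[
  V_n(k) = 2\sum_{i=0}^k \binom{n-1}{i}
\]
for all integers~$k \geq 0$, and is linear between consecutive integers.  The
\defi{radius} of a nonempty pure set~$A \subseteq Q_n$ is the
number~$\rho(A) \in (-1, n/2 - 1]$ such that~$V_n(\rho(A)) = |A|$; in
particular,~$\rho(C(v, k)) = k$.

Let~$t$ be an integer.  A pair~$(A, B)$ of subsets of~$Q_n$ is
\defi{$t$-admissible} if for all~$x \in A$ and~$y \in B$ we
have~$d(x, y) \equiv t \pmod 2$ and
\begin{equation}%
  \label{eq:admissible}
  d(x, y) \leq t\qquad\text{or}\qquad d(x, y) \geq \max\{t + 4, n - t\}.
\end{equation}
If~$A$ and~$B$ are nonempty, then the congruence forces both to be pure.  Given
the congruence, condition~\eqref{eq:admissible} has a simple meaning.
For~$t \leq n/2 - 2$ it forbids the inner products of absolute value less
than~$n - 2t$.  For~$t \geq n/2 - 2$ it forbids the single distance~$t + 2$.
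For~$t = n/2 - 2$, where the two descriptions meet, it forbids orthogonality.
Our main result is:

\begin{theorem}%
  \label{thm:main}
  Let~$n \geq 2$ be even and let~$t$ be an integer.  If~$A$, $B \subseteq Q_n$
  are nonempty and~$(A, B)$ is $t$-admissible, then
  \[
    \rho(A) + \rho(B) \leq t.
  \]
  If~$t \leq n/2 - 2$, then equality holds if and only if~$A = C(v, k)$
  and~$B = C(v, t - k)$ for some~$v \in Q_n$ and some
  integer~$0 \leq k \leq t$.
\end{theorem}

There is no error term, and the two sets may have any sizes, from a single point
to a constant fraction of the cube.  In~\S\ref{sec:consequences} we derive
Theorems~\ref{thm:iso} and~\ref{thm:frankl} from it, as well as a version of
Kleitman's isodiametric theorem for lines and a bound for two sets that avoid an
arbitrary distance.

%=====================================================================

\subsection{Upper bounds}

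Three methods have been used to bound~$\alpha(\Omega_n)$.  The first is the rank
argument modulo a prime of Frankl and Wilson~\cite{FranklW1981}.  With it,
Frankl~\cite{Frankl1986} determined~$\alpha(\Omega_n)$ when~$n/4$ is a power of
an odd prime, and Ihringer and Tanaka~\cite{IhringerT2019} did so when~$n$ is a
power of~2.  The argument shows that a matrix indexed by an independent set is
nonsingular because of its diagonal, so it does not apply to a pair of unrelated
sets.  Theorems~\ref{thm:iso} and~\ref{thm:main} appear to be new even in these
dimensions.

The second method is semidefinite programming.  De Klerk and
Pasechnik~\cite{KlerkP2007} settled~$n = 16$ with Schrijver's 3-point
bound~\cite{Schrijver2005}.  A referee of~\cite{IhringerT2019} settled~$n = 24$
with the 4-point bound of Gijswijt, Mittelmann, and
Schrijver~\cite{GijswijtMS2012}.  Ihringer and Tanaka asked whether hierarchies
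can reach further dimensions, and posed~$n = 40$ as the first open case.

The third method is the density-increment argument of Frankl and
R\"odl~\cite{FranklR1987}, which deletes one coordinate at a time and replaces a
pair of families by unions and intersections of their sections.  It needs no
arithmetic hypothesis, and it gives the bound~$1.99^n$, whereas the value in
Theorem~\ref{thm:frankl} is~$(1.7547\ldots + o(1))^n$.  Bounds of this kind can
also be deduced from the prime case, as shown by Keevash and
Long~\cite{KeevashL2017}; the more efficient reduction of Kupavskii, Sagdeev,
and Zakharov still loses a factor of~3 or~4 in the exponent (see Akhiiarov,
Koshelev, Kupavskii, and Raigorodskii~\cite[\S1 and~\S4.1]{AkhiiarovKKR2026}).

Our proof belongs to the third kind, and the idea of pairing the union of two
sections of one set with the intersection of two sections of the other is taken
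from Frankl and R\"odl.  The linearly interpolated radius is familiar from
Harper's inequality~\cite{Harper1966} and the fractional Hamming balls of
Bollob\'as and Leader~\cite{BollobasL1991}.  Two further steps make the argument
exact.  We delete two coordinates at a time, which preserves purity and splits a
double cap into four double caps~(\S\ref{sec:sections}).  We also choose the two
coordinates: in~\S\ref{sec:balanced} we show that if no choice is suitable, then
the set has a center, and a second-moment estimate around this center bounds its
size.  That estimate has a counterpart in the cap moment bound used on the
sphere in~\cite{IbiapinaGPBF2026}.  The proof is self-contained and involves no
computation.

%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%

\section{Preliminaries}

Until~\S\ref{sec:consequences}, the dimension~$n$ is even.  We
set~$\binom{a}{b} = 0$ unless~$0 \leq b \leq a$.  It is convenient to
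put~$\rho(\emptyset) = -\infty$ and~$V_n(-\infty) = 0$.
Then~$|A| = V_n(\rho(A))$ for every pure~$A \subseteq Q_n$, and the inequality
of Theorem~\ref{thm:main} is trivially true when one of the sets is empty.  The
radius of a set is always taken in the cube that contains it.

For~$a \in [-\infty, \infty)$ write~$(a)_+ = \max\{a, 0\}$
and~$(a)_- = \max\{-a, 0\}$.

%=====================================================================

\subsection{Double caps}

By Pascal's rule,
\begin{equation}%
  \label{eq:pascal}
  \binom{n}{k} + \binom{n}{k-2} + \binom{n}{k-4} + \cdots
  = \sum_{i=0}^k \binom{n-1}{i},
\end{equation}
and so~$|C(v, k)| = V_n(k)$.  For~$n \geq 4$, the
identity~$i(n-i)\binom{n}{i} = n(n-1)\binom{n-2}{i-1}$ together
with~\eqref{eq:pascal} gives
\begin{equation}%
  \label{eq:cap-moment}
  \sum_{x \in C(v, k)} d(x, v)(n - d(x, v)) = n(n-1) V_{n-2}(k-1).
\end{equation}

The slope of~$V_n$ on~$[k-1, k]$ is~$2\binom{n-1}{k}$ for every integer~$k$.
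From this we read off the following properties.
\begin{enumerate}
\item[(V1)] $V_n$ is nondecreasing and maps~$[-1, n/2 - 1]$ bijectively
  onto~$[0, 2^{n-1}]$.

\item[(V2)] $V_n$ is convex on~$(-\infty, n/2]$, and its slope strictly
  increases at each of the points~$0$, $1$, \dots,~$n/2 - 2$.

\item[(V3)] If~$n \geq 4$, then
  $V_n(r) = V_{n-2}(r) + 2V_{n-2}(r-1) + V_{n-2}(r-2)$ for all~$r \in \R$.

\item[(V4)] If~$n \geq 4$ and~$0 \leq r < n/2 - 1$,
  then~$\Delta(r) = V_n(r) - 4V_{n-2}(r-1)$ is positive.
\end{enumerate}
For~(V3), compare slopes using Pascal's rule twice.  For~(V4), note
that~$\Delta$ is linear between consecutive integers and that by~(V3) its value
at an integer~$k$ is~$2\binom{n-3}{k} - 2\binom{n-3}{k-1}$.  This is positive
for~$0 \leq k \leq n/2 - 2$ and zero for~$k = n/2 - 1$.

A double cap has only one maximal admissible partner:

\begin{lemma}%
  \label{lem:partner}
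  Let~$0 \leq k \leq t \leq n/2 - 2$ be integers and let~$v \in Q_n$.  The
  pair $(C(v, k), B)$ is $t$-admissible if and only
  if~$B \subseteq C(v, t - k)$.
\end{lemma}

\begin{proof}
Here~$\max\{t+4, n-t\} = n - t$, and sufficiency follows from the triangle
inequality.

For necessity, take~$y \in B$.  Since~$C(-v, k) = C(v, k)$, we may assume
that $j = d(y, v) \leq n/2$.  The congruence in the definition of admissibility
gives $j + k \equiv t \pmod 2$.  So if~$y \notin C(v, t-k)$,
then~$j + k \geq t + 2$.

If~$j \leq t + 2$, then change the sign of~$t + 2 - j$ coordinates of~$v$ in
which~$v$ agrees with~$y$.  This gives a point~$x \in C(v, k)$
with~$d(x, y) = t + 2$.  If~$j > t + 2$, then let~$x = v$ when~$k$ is even, and
let~$x$ be a point with~$d(x, v) = 1$ and~$d(x, y) = j - 1$ when~$k$ is odd.  In
all cases~$x \in C(v, k)$ and~$t < d(x, y) < n - t$, a contradiction.
\end{proof}

%=====================================================================

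\subsection{Deleting two coordinates}%
\label{sec:sections}

Let~$n \geq 4$, fix distinct coordinates~$i$ and~$j$, and index the coordinates
of~$Q_{n-2}$ by the remaining ones.  For a sign~$\eps \in \{+1, -1\}$,
each~$z \in Q_{n-2}$ has two \defi{$\eps$-lifts}, namely the two
points~$x \in Q_n$ that extend~$z$ and satisfy~$x_i x_j = \eps$.
For~$A \subseteq Q_n$ set
\[
  \begin{split}
    U_{ij}^\eps(A) &= \{\, z \in Q_{n-2} : \text{some $\eps$-lift of~$z$ is
      in~$A$}\,\},\\
    I_{ij}^\eps(A) &= \{\, z \in Q_{n-2} : \text{both $\eps$-lifts of~$z$ are
      in~$A$}\,\}.
  \end{split}
\]
These are the union and the intersection of two sections of~$A$, hence
\begin{equation}%
  \label{eq:split}
  |\{\, x \in A : x_i x_j = \eps\,\}| = |U_{ij}^\eps(A)| + |I_{ij}^\eps(A)|.
\end{equation}
If~$A$ is pure, then so is each of the four sets.  We drop the subscript when
the pair of coordinates is fixed.

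As an example, say~$A$ is a double cap of radius~$k$, with~$2 \leq k \leq n/2 -
2$, centered at the all-ones vector.  Then~$U^{+1}(A)$, $U^{-1}(A)$,
$I^{-1}(A)$, and~$I^{+1}(A)$ are double caps of radii~$k$, $k-1$, $k-1$,
and~$k-2$, in agreement with~(V3).

\begin{lemma}%
  \label{lem:reduction}
  If~$(A, B)$ is $t$-admissible in~$Q_n$, then for each sign~$\eps$:
  \begin{enumerate}
  \item[(i)] $(U^\eps(A), U^{-\eps}(B))$ is $(t-1)$-admissible in~$Q_{n-2}$;

  \item[(ii)] $(U^\eps(A), I^\eps(B))$ and~$(I^\eps(A), U^\eps(B))$ are
    $(t-2)$-admissible in~$Q_{n-2}$.
  \end{enumerate}
\end{lemma}

\begin{proof}
Take a point in each set of the pair under consideration and let~$\delta$ be
their distance in~$Q_{n-2}$.

An $\eps$-lift and a $(-\eps)$-lift differ in exactly one of the coordinates~$i$
and~$j$.  So in case~(i) the distance~$\delta + 1$ occurs between~$A$ and~$B$.
Hence~$\delta \equiv t - 1 \pmod 2$, and either~$\delta \leq t - 1$ or
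\[
  \delta \geq \max\{t + 3, n - t - 1\} = \max\{(t-1) + 4, (n-2) - (t-1)\}.
\]

In case~(ii) both~$\delta$ and~$\delta + 2$ occur between~$A$ and~$B$.  The two
ranges in~\eqref{eq:admissible} are at least~4 apart, so~$\delta$
and~$\delta + 2$ lie in the same range.  Hence~$\delta \equiv t - 2 \pmod 2$,
and either~$\delta \leq t - 2$ or
\[
  \delta \geq \max\{t + 4, n - t\} \geq \max\{(t-2) + 4, (n-2) -
  (t-2)\}.\qedhere
\]
\end{proof}

%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%

\section{A balanced pair of coordinates}%
\label{sec:balanced}

Lemma~\ref{lem:reduction}(i) says nothing if, for instance,~$x_i = x_j$ on both
sets.  We need two coordinates for which each sign is represented at least as
well as the rarer sign is in a double cap.  Call the pair~$\{i, j\}$
\defi{$r$-balanced} for~$A$ if
\[
  |U_{ij}^{+1}(A)| > V_{n-2}(r-1)\qquad\text{and}\qquad
  |U_{ij}^{-1}(A)| > V_{n-2}(r-1).
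\]

\begin{theorem}%
  \label{thm:balanced}
  Let~$n \geq 4$ be even, let~$0 < r < n/2 - 1$ be a real number, and
  let~$A \subseteq Q_n$ be a pure set with~$|A| \geq V_n(r)$.  If no pair of
  coordinates is $r$-balanced for~$A$, then~$|A| = V_n(r)$.  If
  moreover~$r \leq n/2 - 2$, then~$A$ is a double cap.
\end{theorem}

The center of the double cap is provided by the next lemma.

\begin{lemma}%
  \label{lem:center}
  Let~$n \geq 4$ and let~$A \subseteq Q_n$ be pure.  Suppose that for every pair
  of coordinates~$\{i, j\}$ there is a sign~$\eps_{ij}$ such
  that~$|U_{ij}^{\eps_{ij}}(A)| < |A| / 4$.  Then there is~$v \in Q_n$ such
  that~$\eps_{ij} = -v_i v_j$ for all~$i \neq j$.
\end{lemma}

\begin{proof}
It is enough to show that~$\eps_{ij} \eps_{il} \eps_{jl} = -1$ for all
distinct~$i$, $j$, and~$l$, since then we can take~$v_1 = 1$
and~$v_i = -\eps_{1i}$ for~$i \geq 2$.

Suppose, after renaming coordinates, that~$\eps_{12} \eps_{13} \eps_{23} = 1$.
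Then exactly two vectors~$w \in Q_3$ satisfy~$w_i w_j = \eps_{ij}$ for
all~$1 \leq i < j \leq 3$.  They are antipodal, so they have opposite parities.

Fix~$z \in Q_{n-3}$ and consider the
fiber~$T_z = \{\, u \in Q_3 : (u, z) \in A\,\}$.  Since~$A$ is pure,~$T_z$ lies
in a parity class of~$Q_3$.  This class contains one of the two vectors above,
say~$w$, and it equals~$\{w, w^{12}, w^{13}, w^{23}\}$, where~$w^{ij}$ is~$w$
with the signs of coordinates~$i$ and~$j$ changed.

If~$\{i, j, l\} = \{1, 2, 3\}$, then the $\eps_{ij}$-lifts of~$(w_l, z)$ with
respect to the coordinates~$i$ and~$j$ are~$(w, z)$ and~$(w^{ij}, z)$.  So
\[
  (w_l, z) \in U_{ij}^{\eps_{ij}}(A)\qquad\text{if and only if}\qquad
  \text{$w \in T_z$ or~$w^{ij} \in T_z$.}
\]
This happens for all three pairs~$\{i, j\}$ if~$w \in T_z$, and for
exactly~$|T_z|$ pairs otherwise; in both cases it happens for at
least~$3|T_z|/4$ pairs.  Summing over~$z$ we get
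\[
  |U_{12}^{\eps_{12}}(A)| + |U_{13}^{\eps_{13}}(A)| + |U_{23}^{\eps_{23}}(A)|
  \geq 3|A|/4,
\]
contrary to the hypothesis.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:balanced}]
For every pair~$\{i, j\}$ pick a sign~$\eps_{ij}$ such that
$|U_{ij}^{\eps_{ij}}(A)| \leq V_{n-2}(r-1)$.  By~(V4) the right side is less
than~$V_n(r)/4 \leq |A|/4$, so Lemma~\ref{lem:center} gives~$v \in Q_n$
with~$\eps_{ij} = -v_i v_j$.

Write~$m(x) = d(x, v)(n - d(x, v))$.  We have~$x_i x_j = \eps_{ij}$ if and only
if~$x$ differs from~$v$ in exactly one of the coordinates~$i$ and~$j$, and there
are~$m(x)$ such pairs.  Double counting and~\eqref{eq:split} then give
\begin{equation}%
  \label{eq:moment-upper}
  \sum_{x \in A} m(x) \leq \sum_{i < j} 2|U_{ij}^{\eps_{ij}}(A)|
  \leq n(n-1) V_{n-2}(r-1).
\end{equation}

Next we bound the same sum from below.  Let~$k = \lceil r\rceil$,
so~$1 \leq k \leq n/2 - 1$, and set
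\[
  \lambda = n(n-1) \binom{n-3}{k-1} \binom{n-1}{k}^{-1}
  = \frac{nk(n-1-k)}{n-2} > 0.
\]
With this choice the function
\[
  \phi(u) = n(n-1) V_{n-2}(u-1) - \lambda V_n(u)
\]
has slope zero on~$[k-1, k]$.  Moreover,
\begin{equation}%
  \label{eq:lambda}
  \begin{split}
    \lambda - k(n-k) &= \frac{k(n - 2k)}{n-2} > 0,\\
    (k+1)(n-k-1) - \lambda &= \frac{(n-k-1)(n - 2k - 2)}{n-2} \geq 0.
  \end{split}
\end{equation}

Let~$X$ be the parity class that contains~$A$.  The distances from the points
of~$X$ to~$v$ are all congruent modulo~2; let~$h \in \{k-1, k\}$ be congruent to
them, so that~$C(v, h) \subseteq X$.  The smaller of~$d(x, v)$ and~$d(x, -v)$ is
at most~$k$ for~$x \in C(v, h)$, and it is at least~$h + 2 \geq k + 1$
for~$x \in X \setminus C(v, h)$.  By~\eqref{eq:lambda}, the
function~$m - \lambda$ is therefore negative on~$C(v, h)$ and nonnegative on the
rest of~$X$.  Using~\eqref{eq:cap-moment} we get
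\begin{equation}%
  \label{eq:moment-lower}
  \sum_{x \in A} (m(x) - \lambda) \geq \sum_{x \in C(v, h)} (m(x) - \lambda)
  = \phi(h) = \phi(r),
\end{equation}
that is,
\[
  \sum_{x \in A} m(x) \geq n(n-1) V_{n-2}(r-1) + \lambda(|A| - V_n(r)).
\]

Comparison with~\eqref{eq:moment-upper} shows that~$|A| = V_n(r)$ and that
equality holds in~\eqref{eq:moment-lower}.  If~$r \leq n/2 - 2$,
then~$k \leq n/2 - 2$ and the second inequality in~\eqref{eq:lambda} is strict.
In this case~$m - \lambda$ is positive on~$X \setminus C(v, h)$, and equality
in~\eqref{eq:moment-lower} means that~$A = C(v, h)$.
\end{proof}

%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%

\section{The isoperimetric inequality}%
\label{sec:proof}

We prove Theorem~\ref{thm:main} by induction on the dimension.  Once a balanced
pair of coordinates is deleted, Lemma~\ref{lem:reduction} and the induction
hypothesis give six linear inequalities between the radii of eight sets.  The
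next theorem extracts from them a bound on the sizes of the original sets.

\begin{theorem}%
  \label{thm:step}
  Let~$n \geq 4$ be even and assume that Theorem~\ref{thm:main} holds in
  dimension~$n - 2$.  Let~$(A, B)$ be $t$-admissible in~$Q_n$ and let~$r$,
  $s \in (0, n/2 - 1)$ be such that
  \[
    r + s = t,\qquad |A| \geq V_n(r),\qquad\text{and}\qquad |B| \geq V_n(s).
  \]
  If some pair of coordinates is $r$-balanced for~$A$, then~$|A| = V_n(r)$
  and~$t > n/2 - 2$.
\end{theorem}

To pass from radii to sizes we use a simple consequence of convexity.

\begin{lemma}%
  \label{lem:convex}
  Let~$n \geq 4$ be even and let~$0 < r < n/2 - 1$.  Suppose that~$c_1$,
  \dots,~$c_4 \in [-\infty, \infty)$ are such that~$p = \sum_l (c_l)_+ \leq 1$
  and~$\sum_l (c_l)_- \geq p$.  Then
  \[
    \sum_{l=1}^4 V_{n-2}(r - 1 + c_l) \leq V_n(r) - (1 - p)\Delta(r).
  \]
  The inequality is strict if for some~$l$ we have~$0 < c_l < 1$ and
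  $r - 1 + c_l \in \{0, 1, \ldots, n/2 - 3\}$.
\end{lemma}

\begin{proof}
By~(V1) and~(V2), the function~$f(c) = V_{n-2}(r - 1 + c)$ is nondecreasing, and
it is convex on~$[-1, 1]$.  Hence
\begin{align}
  f(c) &\leq f(0) + c\,(f(1) - f(0))&&\text{for~$0 \leq c \leq 1$,}
         \label{eq:chord}\\
  f(c) &\leq f(0) - \min\{-c, 1\}(f(0) - f(-1))&&\text{for~$-\infty \leq c \leq
         0$.}\notag
\end{align}
Since~$\sum_l \min\{(c_l)_-, 1\} \geq \min\{\sum_l (c_l)_-, 1\} \geq p$, adding
these bounds gives
\[
  \sum_{l=1}^4 f(c_l) \leq 4f(0) + p\,(f(1) - 2f(0) + f(-1)).
\]
By~(V3), the right side equals
$4f(0) + p\Delta(r) = V_n(r) - (1-p)\Delta(r)$.  Under the additional
hypothesis,~(V2) says that the slope of~$f$ strictly increases at the
point~$c_l \in (0, 1)$, so~\eqref{eq:chord} is strict for~$c = c_l$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:step}]
Both sets are nonempty, hence pure.  Fix a pair of coordinates that is
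$r$-balanced for~$A$, and for each sign~$\eps$ write
\[
  \begin{aligned}
    a_\eps &= \rho(U^\eps(A)) - (r-1),&\qquad
    a'_\eps &= \rho(I^\eps(A)) - (r-1),\\
    b_\eps &= \rho(U^\eps(B)) - (s-1),&
    b'_\eps &= \rho(I^\eps(B)) - (s-1).
  \end{aligned}
\]
The choice of coordinates gives~$a_{+1} > 0$ and~$a_{-1} > 0$.
From~\eqref{eq:split} we have
\[
  |A| = \sum_\eps \bigl(V_{n-2}(r - 1 + a_\eps) + V_{n-2}(r - 1 + a'_\eps)\bigr),
\]
and likewise for~$B$.  Since~$(r - 1) + (s - 1) = t - 2$,
Lemma~\ref{lem:reduction} and Theorem~\ref{thm:main} in dimension~$n - 2$ give,
for both signs,
\begin{gather}
  a_\eps + b_{-\eps} \leq 1,\label{eq:cross}\\
  a_\eps + b'_\eps \leq 0\qquad\text{and}\qquad a'_\eps + b_\eps \leq
  0.\label{eq:same}
\end{gather}

Set
\[
  p = \sum_\eps \bigl((a_\eps)_+ + (a'_\eps)_+\bigr)\qquad\text{and}\qquad
  q = \sum_\eps \bigl((b_\eps)_+ + (b'_\eps)_+\bigr).
\]
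The inequalities~\eqref{eq:same} match the four numbers of~$A$ with the four
numbers of~$B$ in such a way that each matched pair has nonpositive sum.  So
\begin{equation}%
  \label{eq:negative}
  \sum_\eps \bigl((a_\eps)_- + (a'_\eps)_-\bigr) \geq q\qquad\text{and}\qquad
  \sum_\eps \bigl((b_\eps)_- + (b'_\eps)_-\bigr) \geq p.
\end{equation}

As both~$a_\eps$ are positive,~\eqref{eq:cross} and~\eqref{eq:same} show
that~$b_\eps < 1$ and~$b'_\eps < 0$ for both signs.  If~$q \geq 1$, then
both~$b_\eps$ must therefore be positive.  By~\eqref{eq:same} both~$a'_\eps$ are
then negative, and~\eqref{eq:cross} gives
\begin{equation}%
  \label{eq:p-plus-q}
  p + q = (a_{+1} + b_{-1}) + (a_{-1} + b_{+1}) \leq 2\qquad\text{if~$q \geq
    1$.}
\end{equation}
Whatever the value of~$q$, it follows that~$\min\{p, q\} \leq 1$.

If~$p \leq q$, then by~\eqref{eq:negative} we can apply Lemma~\ref{lem:convex}
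to the four numbers of~$A$, obtaining
\begin{equation}%
  \label{eq:size-A}
  V_n(r) \leq |A| \leq V_n(r) - (1 - p)\Delta(r),
\end{equation}
and~(V4) gives~$p = 1$.  If~$q \leq p$, then the same argument applied to~$B$
and~$s$ gives~$q = 1$.  So~$\min\{p, q\} = 1$, and now~\eqref{eq:p-plus-q} shows
that~$p = q = 1$.  In particular~\eqref{eq:size-A} does hold,
and~$|A| = V_n(r)$.

Since~$p = q = 1$, equality holds in~\eqref{eq:p-plus-q},
whence~$a_{+1} + b_{-1} = 1$ with both terms positive.  Thus~$0 < a_{+1} < 1$,
and~$(U^{+1}(A), U^{-1}(B))$ is a $(t-1)$-admissible pair of nonempty sets whose
radii add up to~$t - 1$.

Suppose that~$t \leq n/2 - 2$.  Then~$t - 1 \leq (n-2)/2 - 2$, so the equality
case of Theorem~\ref{thm:main} in dimension~$n - 2$ shows that~$U^{+1}(A)$ is a
double cap.  Its radius~$r - 1 + a_{+1}$ is a nonnegative integer smaller
than~$r$, and~$r < t \leq n/2 - 2$.  By Lemma~\ref{lem:convex} the second
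inequality in~\eqref{eq:size-A} is then strict, which is absurd.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:main}]
We use induction on~$n$.  The argument appeals to the induction hypothesis only
when~$n \geq 4$, so it also covers the base case~$n = 2$.

Let us first see that
\begin{equation}%
  \label{eq:one-point}
  \rho(A) \leq t\qquad\text{and}\qquad \rho(B) \leq t.
\end{equation}
This is clear if~$t \geq n/2 - 1$.  If~$t \leq n/2 - 2$, then take
any~$x \in A$.  Since~$B$ is nonempty, admissibility implies that~$t \geq 0$
and~$B \subseteq C(x, t)$, so~$\rho(B) \leq t$.  The bound for~$A$ follows by
symmetry.

Suppose that~$\rho(A) + \rho(B) > t$, and choose real numbers~$r < \rho(A)$
and~$s < \rho(B)$ with~$r + s = t$.  By~\eqref{eq:one-point} both are smaller
than~$t$, hence both are positive.  They are also smaller than~$n/2 - 1$, which
forces~$n \geq 4$, and~(V1) gives~$|A| > V_n(r)$ and~$|B| > V_n(s)$.  By
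Theorem~\ref{thm:balanced} some pair of coordinates is $r$-balanced for~$A$.
But then Theorem~\ref{thm:step} gives~$|A| = V_n(r)$, a contradiction.  This
proves the inequality.

Now let~$t \leq n/2 - 2$.  The pairs of double caps in the statement have radii
adding up to~$t$, and they are $t$-admissible by Lemma~\ref{lem:partner}.
Conversely, suppose that~$r = \rho(A)$ and~$s = \rho(B)$ add up to~$t$.
By~\eqref{eq:one-point} we have~$r$, $s \in [0, t]$.  It suffices to show that
one of the two sets is a double cap~$C(v, k)$: by Lemma~\ref{lem:partner} the
other one is then a subset of~$C(v, t-k)$ of radius~$t - k$, and so it is all
of~$C(v, t-k)$.

If~$r = 0$, then for~$x \in A$ the set~$B$ is a subset of~$C(x, t)$ of
radius~$t$, so~$B = C(x, t)$.  The case~$s = 0$ is symmetric.
Otherwise~$0 < r, s < n/2 - 2$.  Since~$t \leq n/2 - 2$, Theorem~\ref{thm:step}
shows that no pair of coordinates is $r$-balanced for~$A$, and
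Theorem~\ref{thm:balanced} shows that~$A$ is a double cap.
\end{proof}

%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%

\section{Consequences}%
\label{sec:consequences}

%=====================================================================

\subsection{The orthogonality graph}

Here we take~$t = n/2 - 2$, so a pair of sets is $t$-admissible if and only if
all distances between them are congruent to~$n/2$ modulo~2 and different
from~$n/2$.

\begin{proof}[Proof of Theorem~\ref{thm:iso}]
Let~$Y$ be the parity class whose points have distance congruent to~$n/2$
modulo~2 from the points of~$A$.  Then~$N(A) \subseteq Y$,
and~$B = Y \setminus N(A)$ is the largest set for which~$(A, B)$ is
$t$-admissible.  If~$A$ is a double cap of radius~$k$, then
Lemma~\ref{lem:partner} gives~$|N(A)| = 2^{n-1} - V_n(t - k)$.

In general~$\rho(A) \geq k$, so Theorem~\ref{thm:main}
gives~$\rho(B) \leq t - k$, that is,
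\[
  |N(A)| \geq 2^{n-1} - V_n(t-k).
\]
If equality holds, then~$\rho(B) = t - k \geq 0$.  So~$B$ is nonempty and the
inequality of Theorem~\ref{thm:main} is tight, whence~$A$ is a double cap of
radius~$k$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:frankl}]
Since~$n/2$ is even, adjacent vertices have the same parity, and a set is
independent if and only if its part in each parity class is.  A pure set~$A$ is
independent exactly when~$(A, A)$ is $t$-admissible.  By Theorem~\ref{thm:main}
we then have~$\rho(A) \leq n/4 - 1$, with equality only for a double cap of
radius~$n/4 - 1$; by Lemma~\ref{lem:partner} every such double cap is
independent.  Finally, two double caps of the same radius lie in different
parity classes if and only if their centers do.
\end{proof}

%=====================================================================

\subsection{An isodiametric theorem for lines}

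For an integer~$0 \leq D < n$, where~$n$ may now be odd, write
\[
  \kappa(n, D) =
  \begin{cases}
    \sum_{i=0}^{D/2} \binom{n}{i}&\text{if~$D$ is even,}\\[2pt]
    2\sum_{i=0}^{(D-1)/2} \binom{n-1}{i}&\text{if~$D$ is odd.}
  \end{cases}
\]
This is the size of a set~$K \subseteq Q_n$ of diameter~$D$: take a Hamming ball
in~$Q_n$ if~$D$ is even, and the product of~$Q_1$ and a Hamming ball
in~$Q_{n-1}$ if~$D$ is odd.  Kleitman~\cite{Kleitman1966} proved that no set of
diameter at most~$D$ is larger.

If we regard the vertices as lines through the origin, then the natural distance
is~$\min\{d(x, y), d(x, -y)\}$.  A set of small diameter in this sense need not
split into two sets of small Hamming diameter, so Kleitman's theorem does not
bound its size.  Theorem~\ref{thm:main} does.

\begin{theorem}%
  \label{thm:lines}
  Let~$n$ and~$D$ be integers with~$0 \leq D \leq n/2 - 1$ and~$n - D$ odd.  The
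  largest size of a set~$A \subseteq Q_n$ such
  that~$\min\{d(x, y), d(x, -y)\} \leq D$ for all~$x$, $y \in A$
  is~$2\kappa(n, D)$.
\end{theorem}

\begin{proof}
The set~$K \cup -K$ satisfies the condition and has~$2\kappa(n, D)$ elements, so
only the upper bound needs proof.

Say~$n$ is even and~$D$ is odd.  If~$A'$ is the part of~$A$ in one parity class,
then the distances within~$A'$ are even, so each is at most~$D - 1$ or at
least~$n - D + 1$.  Since~$D - 1 \leq n/2 - 2$, the pair~$(A', A')$ is
$(D-1)$-admissible.  Theorem~\ref{thm:main}
gives~$|A'| \leq V_n((D-1)/2) = \kappa(n, D)$.

Say~$n$ is odd and~$D$ is even.  Append to each point of~$A$ its parity as an
extra coordinate, obtaining a set~$A' \subseteq Q_{n+1}$.  This rounds every
distance up to an even number, so the distances within~$A'$ are at most~$D$ or
at least~$n + 1 - D$.  Since~$D \leq (n+1)/2 - 2$, the pair~$(A', A')$ is
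$D$-admissible in~$Q_{n+1}$, and
so~$|A| = |A'| \leq V_{n+1}(D/2) = 2\kappa(n, D)$.
\end{proof}

Some condition on parities is needed: for~$n \equiv 2 \pmod 4$
and~$D = n/2 - 1$, a whole parity class satisfies the distance condition.

%=====================================================================

\subsection{An arbitrary forbidden distance}

The range~$t \geq n/2 - 2$ of Theorem~\ref{thm:main} gives a form of the
Frankl--R\"odl theorem for two sets that is uniform in the dimension, the
distance, and the sizes.

\begin{theorem}%
  \label{thm:any-distance}
  Let~$n \geq 2$ be even, let~$0 \leq D \leq n$ be an integer, and let~$r$
  and~$s$ be real numbers with~$r + s = \max\{D, n - D\} - 2$.  Suppose that all
  distances between~$A$, $B \subseteq Q_n$ are congruent to~$D$ modulo~$2$.
  If~$|A| > V_n(r)$ and~$|B| > V_n(s)$, then~$d(x, y) = D$ for some~$x \in A$
  and~$y \in B$.
\end{theorem}

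\begin{proof}
Replacing~$B$ by~$-B$ replaces~$D$ by~$n - D$, so we may assume
that~$D \geq n/2$.  If the distance~$D$ does not occur, then~$(A, B)$ is a
$(D-2)$-admissible pair of nonempty sets.  But~$\rho(A) > r$ and~$\rho(B) > s$,
contradicting Theorem~\ref{thm:main}.
\end{proof}

These thresholds are optimal up to a factor of~2.  Indeed, let~$D \geq n/2$ and
let~$r$, $s \geq 0$ be integers with~$r + s = D - 2$.  Fix~$v \in Q_n$, let~$A$
consist of the points at distance~$r$, $r - 2$, $r - 4$,~\dots\ from~$v$, and
define~$B$ in the same way with~$s$.  All distances between~$A$ and~$B$ are
congruent to~$D$ modulo~2 and at most~$D - 2$, while by~\eqref{eq:pascal} the
two sets have sizes~$V_n(r)/2$ and~$V_n(s)/2$.  The pair~$(A, -B)$ does the same
for the distance~$n - D$.

For~$D = n/2$ the thresholds are attained, by double caps.  For other distances
our argument does not determine the exact optimum.  The obstacle is
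Theorem~\ref{thm:balanced}, which treats~$v$ and~$-v$ alike and so cannot
exploit the fact that, for~$D \neq n/2$, a cap and its antipode are subject to
different constraints.

\end{document}
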